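\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{remark}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\bh}{\mathbf{h}}
\begin{document}

\title[Long-range order via linear flows]{Long-range order in the 2-D $O(N)$ model via linear flows in whole space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract.} We consider the stochastic Ginzburg-Landau dynamics of an $N$-component order parameter carried by a linear flow in $\R^d$, $d\ge2$, with noise that is white in time and smooth in space. For elongational flows we prove that the $O(N)$ symmetry is spontaneously broken for every finite $N$, already in the plane. This holds at any temperature if the strain is large, and at low temperature if the strain rate exceeds twice the linear growth rate. It confirms in these regimes a prediction of Minami and Nakano, derived by them for $N=\infty$. We also prove that the transition is continuous, with the exact exponents $\beta=1/2$, $\gamma=1$, $\delta=3$. For the steady Couette flow we prove long-range order in every uniformly convex spin-wave model. The proofs rest on the extra decay which a linear flow gives to the Green's function in the whole space.

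\section{Introduction}

This paper concerns the $O(N)$ model in the background of a linear incompressible flow:
\begin{equation}\label{model}
\partial_t\phi+Ax_2\partial_{1}\phi+Bx_1\partial_{2}\phi-\Delta\phi=r\phi-|\phi|^2\phi+\bh+\sqrt{2T}\,\rho*\dot W,\qquad x\in\R^d,\ \ d\ge2.
\end{equation}
The order parameter $\phi(t,x)$ takes values in $\R^N$, $T>0$ is the temperature, $r$ is the control parameter and $\bh\in\R^N$ is an external field. The noise $\dot W$ is an $\R^N$-valued space-time white noise. It is convolved in space with a fixed ultraviolet cutoff $\rho\in C_c^\infty(\R^d)$, $\rho\ge0$, $\int\rho=1$. Up to a rotation, every linear incompressible flow in the plane has the form $(Ax_2,Bx_1)$. For $A>0$ and $B=0$ it is the Couette flow. For $A,B>0$ it is called elongational, and $\sigma\equiv\sqrt{AB}$ is its strain rate.

\vskip .05in

Without flow and cutoff, \eqref{model} is Model A of \cite{hh}, the relaxational dynamics of the $|\phi|^4$ theory. For $N\ge2$ and $\bh=0$ it has a continuous symmetry. By the Hohenberg-Mermin-Wagner theorem \cite{ho,mw}, such a symmetry cannot be broken in two dimensions in equilibrium. The obstruction is the logarithmic divergence of the phase fluctuations at large scales, which the cutoff $\rho$ does not affect.

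\vskip .05in

A flow drives the system out of equilibrium. Onuki and Kawasaki \cite{ok} predicted that shear makes the critical behavior of a fluid classical, and the sheared $O(N)$ model with $N=\infty$ was studied in \cite{cglz}. Nakano, Minami and Sasa \cite{nms} found, by linearization and simulation, that the planar $O(2)$ model has long-range order under Couette flow. Scaling and renormalization group arguments can be found in \cite{i,in}. The work closest to ours is that of Minami and Nakano \cite{mn}, who treated all planar linear flows in the limit $N\to\infty$. They found that shear and elongational flows produce long-range order with a square-root onset of the magnetization, and they stated the expectation that the order survives at finite $N$ \cite[Section VI]{mn}.

\vskip .05in

However, these arguments are perturbative or numerical, or concern $N=\infty$, where the dynamics is effectively Gaussian. They do not control the rare large fluctuations which occur somewhere at all times in an infinite system. This is a real issue: in another nonequilibrium XY model, the order predicted by linearization is reported to be destroyed by phase slips \cite{slip}. We know of no proof of long-range order for \eqref{model} in the plane with $2\le N<\infty$, for any flow.

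\vskip .05in

We give such a proof for elongational flows. Given $r_0>0$, we assume one of the following conditions:
\begin{itemize}
\item[(H1)] $\sigma>2r_0$, and $T$ is sufficiently small;
\item[(H2)] $T>0$ is arbitrary, and $\sigma$ is sufficiently large.
\end{itemize}
The thresholds depend only on $N,d,\rho,r_0$, on the size of the initial value, and on $\sigma$ in (H1) or $T$ in (H2). A \emph{stationary solution} is an adapted solution defined for all $t\in\R$ whose law is invariant under time shifts.

\begin{thm}\label{lro}
(Elongational case: long-range order.) Let $N\ge1$, $d\ge2$, $A,B,r>0$ and $\bh=0$. Assume (H1) or (H2) with $r_0=r$. Then there is $m_*>0$ such that, for every unit vector $\be\in\R^N$, equation \eqref{model} has a stationary solution $\phi^*$ with
\begin{equation}\label{order}
\E\phi^*(t,x)=m_*\be,\qquad\lim_{|x-x'|\to\infty}\E\big[\phi^*(t,x)\cdot\phi^*(t,x')\big]=m_*^2.
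\end{equation}
The solution $\phi$ with initial value $\sqrt r\,\be$ satisfies
\begin{equation}\label{conv}
\lim_{t\to\infty}\sup_x\E|\phi(t,x)-\phi^*(t,x)|^2=0.
\end{equation}
Moreover, $m_*\to\sqrt r$ as $T\to0$ in (H1), and as $\sigma\to\infty$ in (H2).
\end{thm}

Under the same conditions we can follow the system through its critical point.

\begin{thm}\label{crit}
(Elongational case: critical behavior.) Let $N\ge1$, $d\ge2$ and $A,B,r_0,a>0$, and assume (H1) or (H2). Let $|r|\le r_0$ and $\bh=h\be$, with $|\be|=1$ and $0\le h\le r_0^{3/2}$. Then the solution with initial value $a\be$ converges, in the sense of \eqref{conv}, to a stationary solution satisfying \eqref{order} with $m_*=m(r,h)\ge0$. There are $r_c\in(-r_0,r_0)$ and $b_1,b_2\in[1/2,2]$ such that $m(r,0)>0$ if and only if $r>r_c$, and
\begin{equation}\label{exp1}
m(r,0)\sim\Big(\frac{b_1}{b_2}(r-r_c)\Big)^{1/2}\ \text{ as }r\downarrow r_c,\qquad m(r_c,h)\sim\Big(\frac h{b_2}\Big)^{1/3}\ \text{ as }h\downarrow0,
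\end{equation}
\begin{equation}\label{exp2}
\partial_hm(r,0+)\sim\frac1{b_1(r_c-r)}\ \text{ as }r\uparrow r_c,\qquad\partial_hm(r,0+)\sim\frac1{2b_1(r-r_c)}\ \text{ as }r\downarrow r_c.
\end{equation}
Here $\sim$ means that the ratio tends to $1$.
\end{thm}

For the Couette flow we treat the spin-wave model, in which the spin is $(\cos\theta,\sin\theta)$ with a real-valued phase $\theta$:
\begin{equation}\label{spin}
\partial_t\theta+Ax_2\partial_1\theta=\nabla\cdot\big((\nabla V)(\nabla\theta)\big)+\sqrt{2T}\,\rho*\dot W,\qquad\theta(0,x)=0,\qquad x\in\R^2.
\end{equation}
Here the noise is scalar. The linear case $V(q)=|q|^2/2$ is the one computed in \cite{nms}.

\begin{thm}\label{couette}
(Couette case.) Let $V\in C^2(\R^2)$ be even, with $\Lambda^{-1}I\le\nabla^2V\le\Lambda I$. There is $C=C(\Lambda,\rho)$ such that for all $A,T,t>0$ and almost all $x,x'$,
$$
\E\,\theta(t,x)^2\le K\equiv CT\log(1+A^{-1/2}),\qquad\E\cos\big(\theta(t,x)-\theta(t,x')\big)\ge1-2K.
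$$
In particular there is long-range order, uniformly in time, at any shear rate if $T$ is small and at any temperature if $A$ is large.
\end{thm}

\begin{remark}
Condition (H2) allows any fixed $B>0$, however small, with $A$ large. Under (H1), Theorem \ref{crit} shows that every elongational flow, however weak, produces a transition at low temperature. Averaging the law of $\phi^*$ over $\be$ gives an $O(N)$-invariant stationary state which still satisfies the second relation in \eqref{order}.
\end{remark}

\begin{remark}
We do not prove long-range order for the full model \eqref{model} when $B=0$, or more generally when $\sigma\le2r$. The model \eqref{spin} has no vortices, so Theorem \ref{couette} does not decide the case $B=0$. The cutoff $\rho$ is fixed throughout, and we do not classify all invariant measures.
\end{remark}

The starting point is an observation of Deng, Shi and Wang \cite{dsw} on the Keller-Segel model. In the whole space, the Green's function of the heat equation with Couette flow \cite{mp} carries the extra factor $(1+A^2t^2/12)^{-1/2}$. This factor acts on the whole solution, with no zero mode left aside, and it makes a large nonlinearity effectively small. We apply this idea to the response of the solution to the noise. By the Clark-Ocone formula, as used for instance in \cite{cknp}, fluctuations are bounded by the time integral of the squared $L^2$ norm of the response. For the planar heat kernel this integral is $\int^\infty dt/t$, which is the Mermin-Wagner divergence. The extra factor removes it. For an elongational flow the factor is exponential, and it also beats the growth $e^{2rt}$ caused by the non-convex potential. (Such flows were used against chemotactic blow-up in \cite{ht}.)

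\vskip .05in

A bound on the fluctuations is not enough near $r_c$, where the magnetization is much smaller than they are. We therefore construct stationary solutions with a prescribed mean $m$, and show that the field needed to sustain them is $m^3-rm$ up to a small error in $C^3$. The difficulty is that the second derivative of the nonlinearity is unbounded, so that H\"older's inequality loses integrability at each step. Lemma \ref{absorb} avoids this loss by using the damping of the cubic term. The dynamics then reduces to a perturbed ordinary differential equation for the mean, in the spirit of the large-diffusion theory of \cite{chs}.

\vskip .05in

Section 2 contains the Green's function and the linear estimates. In Section 3 we construct the stationary solutions and prove the three theorems. The appendix contains a determinant computation and the proof of well-posedness.

\section{Green's functions and computational lemmas}

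\subsection{Green's function}

Let $Mx=(Ax_2,Bx_1,0,\dots,0)$ and $\cL=\Delta-Mx\cdot\nabla$. The operator $\cL$ generates the diffusion $dX=-MX\,dt+\sqrt2\,d\mathcal B$, with $\mathcal B$ a Brownian motion. Hence $P_t=e^{t\cL}$ has the kernel
$$
\mathbb G(x,t;y)=\mathbb H_t(e^{-tM}x-y),\qquad\mathbb H_t(z)=\frac{\exp(-z\cdot Q_t^{-1}z/4)}{(4\pi)^{d/2}(\det Q_t)^{1/2}},\qquad Q_t=\int_0^te^{-sM}e^{-sM^{\top}}ds.
$$
Let $\mathscr D(t)$ be the determinant of the upper left $2\times2$ block of $Q_t$. The appendix shows that
\begin{equation}\label{det}
\mathscr D(t)=t^2+\frac{(A+B)^2}{4\sigma^2}\Big(\frac{\sinh^2\sigma t}{\sigma^2}-t^2\Big)\ \ (A,B>0),\qquad\mathscr D(t)=t^2\Big(1+\frac{A^2t^2}{12}\Big)\ \ (B=0).
\end{equation}
The linear response to the noise at the point $(s,w)$ is, for $t\ge s$,
$$
\Gamma_{s,w}(t,x)\equiv\sqrt{2T}\,P_{t-s}[\rho(\cdot-w)](x)=\sqrt{2T}\,(\mathbb H_{t-s}*\rho)(e^{-(t-s)M}x-w)\ge0.
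$$
Thus $\int\Gamma_{s,w}(t,x)^2dw=2Tg(t-s)$, where $g(t)\equiv\|\mathbb H_t*\rho\|_{L^2}^2$. For $\lambda>0$ we define
\begin{equation}\label{kappa}
\kappa^2\equiv2T\int_0^\infty e^{2\lambda t}g(t)\,dt.
\end{equation}

\begin{lemma}\label{green}
Let $A,B>0$. Then $g(t)\le C_\rho\min\{1,\sigma/\sinh\sigma t\}$. Consequently $\kappa\to0$ as $T\to0$ if $\sigma>2\lambda$ is fixed, and $\kappa\to0$ as $\sigma\to\infty$ if $T$ and $\lambda$ are fixed.
\end{lemma}

\begin{proof}
Clearly $g\le\|\rho\|_{L^2}^2$. The function $\mathbb H_t$ is the product of a planar Gaussian, with squared $L^2$ norm $(8\pi)^{-1}\mathscr D^{-1/2}$, and a probability density in the remaining variables. Young's inequality gives $g\le C_\rho\mathscr D^{-1/2}$. Since $(A+B)^2\ge4\sigma^2$, we have $\mathscr D\ge\sigma^{-2}\sinh^2\sigma t$. Finally, $\sigma/\sinh\sigma t$ decreases to $0$ as $\sigma\to\infty$, so dominated convergence applies.
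\end{proof}

We take $\lambda=(2r_0+\sigma)/4$ under (H1) and $\lambda=2r_0$ under (H2), and set
$$
\mu\equiv\lambda-r_0>0,\qquad R\equiv\max\{a,2\sqrt{r_0}\}.
$$
By Lemma \ref{green}, it suffices to prove Theorems \ref{lro} and \ref{crit} when $\kappa\le1$ is small in terms of $N,r_0,\lambda,a$. Unless stated otherwise, $C$ depends only on these parameters and on the exponent $p$ in use. We always assume $|r|\le r_0$, and $\|\cdot\|_p$ denotes the norm of $L^p(\Omega)$.

\subsection{Computational lemmas: comparison and fluctuations}

A function of $(t,x)$ is called \emph{tempered} if it is continuous and grows at most polynomially in $x$, locally uniformly in $t$. Equations of the form $\partial_tu=\cL u+f$ are understood in the Duhamel sense, with $u$ and $f$ tempered.

\begin{lemma}\label{convex}
Let $\partial_tu=\cL u+f$ for $t\ge s$. Let $\Phi$ be convex and $C^2$, with polynomially bounded derivatives, on a closed convex set containing the range of $u$. If $\nabla\Phi(u)\cdot f\le b\,\Phi(u)+q$ with $b\in\R$ and $q$ tempered, then
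$$
\Phi(u(t))\le e^{b(t-s)}P_{t-s}\Phi(u(s))+\int_s^te^{b(t-\tau)}P_{t-\tau}q(\tau)\,d\tau.
$$
In particular, if $f=(r-\cS)u+f_0$ with a nonnegative symmetric matrix field $\cS$, then
\begin{equation}\label{kato}
|u(t)|\le e^{r_0(t-s)}P_{t-s}|u(s)|+\int_s^te^{r_0(t-\tau)}P_{t-\tau}|f_0(\tau)|\,d\tau.
\end{equation}
\end{lemma}

\begin{proof}
Start the diffusion $X$ at $x$. Then $u(t-\tau,X_\tau)+\int_0^\tau f(t-\tau',X_{\tau'})d\tau'$ is a continuous martingale with all moments. Apply It\^o's formula to $e^{b\tau}\Phi(u(t-\tau,X_\tau))$, drop the nonnegative second order term, and take expectations at $\tau=t-s$. For \eqref{kato}, take $\Phi(u)=(\epsilon+|u|^2)^{1/2}$ and let $\epsilon\to0$.
\end{proof}

Let $D_{s,w}$ be the Malliavin derivative with respect to one component of $W$. All our bounds hold for each component, and sums over components are absorbed in $C$. The Clark-Ocone formula \cite{nu} reads $X-\E X=\iint\E[D_{s,w}X|\mathcal F_s]\,W(ds,dw)$. With the Burkholder and Minkowski inequalities it gives, for $p\ge2$,
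\begin{equation}\label{poincare}
\|X-\E X\|_p^2\le C\iint\|D_{s,w}X\|_p^2\,dw\,ds,\qquad|\mathrm{Cov}(X,Y)|\le C\iint\|D_{s,w}X\|_2\|D_{s,w}Y\|_2\,dw\,ds.
\end{equation}
For an adapted field $X(t,x)$, let $[X]_p$ be the smallest constant such that
$$
\|D_{s,w}X(t,x)\|_p\le[X]_p\,e^{\lambda(t-s)}\Gamma_{s,w}(t,x)\qquad\text{for all }s\le t\text{ and all }x,w.
$$
Then \eqref{kappa} and \eqref{poincare} yield
\begin{equation}\label{fluct}
\|X(t,x)-\E X(t,x)\|_p\le C\kappa[X]_p.
\end{equation}
In the next lemma the source $f_1$ is unbounded, but no integrability is lost.

\begin{lemma}\label{absorb}
Let $p\ge2$, fix $(s,w)$ and write $\Gamma=\Gamma_{s,w}$. Consider tempered random fields with
$$
\partial_t\zeta=\cL\zeta+(r-\cS)\zeta+f_1+f_2,\qquad\zeta(s)=0,
$$
where $\cS\ge UI\ge0$ and $|f_1|\le6\sqrt U\,\Gamma Y$ with $Y\ge0$. Suppose that $\|Y(\tau,y)\|_p\le K(\tau)$ and $\|f_2(\tau,y)\|_p\le K(\tau)\Gamma(\tau,y)$ for all $\tau\ge s$ and all $y$. Then
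$$
\|\zeta(t,x)\|_p^p\le C\,\Gamma(t,x)^p\int_s^te^{p(\lambda-\mu/2)(t-\tau)}K(\tau)^p\,d\tau.
$$
\end{lemma}

\begin{proof}
The function $\Gamma_\epsilon=\Gamma+\epsilon$ solves $\partial_t\Gamma_\epsilon=\cL\Gamma_\epsilon$. We apply Lemma \ref{convex} to the pair $(\zeta,\Gamma_\epsilon)$ and the jointly convex function $\Phi=|\zeta|^p\Gamma_\epsilon^{1-p}$. Put $z=|\zeta|/\Gamma_\epsilon$, so that $\Phi=\Gamma_\epsilon z^p$. Since $-Uz^2+6\sqrt UYz\le9Y^2$, Young's inequality gives
$$
\begin{aligned}
\nabla_\zeta\Phi\cdot\big((r-\cS)\zeta+f_1+f_2\big)&\le p\Gamma_\epsilon\big(r_0z^p+9Y^2z^{p-2}+z^{p-1}|f_2|/\Gamma_\epsilon\big)\\
&\le p(r_0+\mu/2)\Phi+C\Gamma_\epsilon\big(Y^p+|f_2|^p/\Gamma_\epsilon^p\big).
\end{aligned}
$$
The last term has expectation at most $CK(\tau)^p\Gamma_\epsilon(\tau)$. Moreover $P_{t-\tau}\Gamma_\epsilon(\tau)=\Gamma_\epsilon(t)$ and $r_0+\mu/2=\lambda-\mu/2$. We take expectations in Lemma \ref{convex}, multiply by $\Gamma_\epsilon(t,x)^{p-1}$ and let $\epsilon\to0$.
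\end{proof}

\subsection{Computational lemma: Couette flow with rough diffusivity}

The extra factor of the Couette flow persists for measurable coefficients. Bounds of this type go back to Nash \cite{na}, and to \cite{pp} for Kolmogorov operators. We give a short proof which is uniform in $A$.

\begin{lemma}\label{nash}
Let $d=2$, $B=0$ and $A\in\R$. Let $\mathsf a(t,x)$ be measurable and symmetric, with $\Lambda^{-1}I\le\mathsf a\le\Lambda I$. The energy solution of $\partial_tu+Ax_2\partial_1u=\nabla\cdot(\mathsf a\nabla u)$ with $u(0)\in L^2$ and $\|u(0)\|_{L^1}\le1$ satisfies
$$
\|u(t)\|_{L^1}\le1,\qquad\|u(t)\|_{L^2}^2\le C_\Lambda\,t^{-1}(1+A^2t^2/12)^{-1/2}.
$$
\end{lemma}

\begin{proof}
In the coordinates $e^{-tM}x$ the equation is in divergence form and uniformly parabolic on bounded time intervals. This justifies the $L^1$ bound and the energy identities. With $J(t)=\|u(t)\|_{L^2}^2$ we have $\int_s^t\|\nabla u\|_{L^2}^2\le\frac\Lambda2(J(s)-J(t))$.

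Write $u(t)=P_{t-s}u(s)+z(t)$, where $\partial_tz=\cL z+\nabla\cdot((\mathsf a-I)\nabla u)$ and $z(s)=0$. The energy estimate gives $\|z(t)\|_{L^2}^2\le\frac{\Lambda^2}2\int_s^t\|\nabla u\|_{L^2}^2$. Also $\|P_{t-s}u(s)\|_{L^2}^2\le(8\pi)^{-1}\mathscr D(t-s)^{-1/2}$. Hence $J(t)\le\mathscr D(t-s)^{-1/2}+\frac{\Lambda^3}2(J(s)-J(t))$, and so
$$
J(t)\le\mathscr D(t-s)^{-1/2}+\vartheta J(s),\qquad\vartheta=\Lambda^3/(2+\Lambda^3)<1.
$$
Choose $q\in(\sqrt\vartheta,1)$ and iterate along the times $q^jt$. Since $J$ is bounded and $\mathscr D(ct)^{-1/2}\le c^{-2}\mathscr D(t)^{-1/2}$ for $0<c\le1$, we obtain
$$
J(t)\le(1-q)^{-2}\sum_{j\ge0}(\vartheta q^{-2})^j\,\mathscr D(t)^{-1/2}.\qedhere
$$
\end{proof}

\section{Stationary solutions, long-range order and critical behavior}

\subsection{Well-posedness and symmetries}

Write $\cN(\phi)=|\phi|^2\phi$. We take $W$ on $\R\times\R^d$ and allow $\bh$ to be a continuous deterministic function of time. A \emph{homogeneous solution} is a solution of \eqref{model} started at some time $t_0$ from a constant vector $\phi_0$. This means that $\phi$ is tempered and
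$$
\phi(t)=\phi_0+Z_{t_0}(t)+\int_{t_0}^tP_{t-s}\big(r\phi-\cN(\phi)+\bh\big)(s)\,ds,\qquad Z_{t_0}(t,x)=\int_{t_0}^t\!\int\Gamma_{s,w}(t,x)\,W(ds,dw).
$$
All solutions below are driven by the same $W$.

\begin{pro}\label{wp}
The homogeneous solution exists for all $t\ge t_0$, and is unique and adapted. On bounded time intervals, $\sup_{t,x}\langle x\rangle^{-6}|\phi|$ has all moments. The variable $\phi(t,x)$ is Malliavin differentiable. For $s\ge t_0$, the field $\zeta=D_{s,w}\phi$ solves
\begin{equation}\label{lin}
\partial_t\zeta=\cL\zeta+(r-\cN'(\phi))\zeta\quad(t>s),\qquad\zeta(s)=\Gamma_{s,w}(s)\,\be_j,
\end{equation}
where $\be_j$ is the coordinate vector of the noise component.
\end{pro}

The proof is in the appendix. Since $\cN'(\phi)=|\phi|^2I+2\phi\otimes\phi\ge|\phi|^2I$, estimate \eqref{kato} gives the pathwise bound
\begin{equation}\label{response}
|D_{s,w}\phi(t,x)|\le e^{r_0(t-s)}\Gamma_{s,w}(t,x),\qquad\text{hence}\qquad[\phi]_p\le1,\quad\|\phi-\E\phi\|_p\le C\kappa.
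\end{equation}

For $b\in\R^d$, the substitution $x\mapsto x+e^{tM}b$ preserves the equation and the law of $W$. So, at a fixed time, the joint law of finitely many homogeneous solutions is translation invariant. We therefore omit $x$ in their moments. The equation is also covariant under time shifts and under $O(N)$. Taking expectations gives
\begin{equation}\label{mean}
\frac d{dt}\E\phi=r\E\phi-\E\cN(\phi)+\bh.
\end{equation}

\subsection{Differences of solutions}

For two fields $\phi,\phi'$ put $\phi_\vartheta=(1-\vartheta)\phi+\vartheta\phi'$ and
$$
\cS=\cS(\phi,\phi')=\int_0^1\cN'(\phi_\vartheta)\,d\vartheta,\qquad U=\int_0^1|\phi_\vartheta|^2d\vartheta.
$$
Then $\cN(\phi)-\cN(\phi')=\cS(\phi-\phi')$, and $\cS$ is a quadratic polynomial in $(\phi,\phi')$. For homogeneous solutions, \eqref{response} and $|\cN''(\phi)|\le6|\phi|$ give
\begin{equation}\label{secant}
\cS\ge UI,\qquad|D_{s,w}\cS(t,x)|\le6\sqrt U\,e^{r_0(t-s)}\Gamma_{s,w}(t,x).
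\end{equation}

\begin{lemma}\label{slave}
Let $\phi,\phi'$ be homogeneous solutions with the same $r$, started at times not later than $t_0$. Their external fields may differ. If $\kappa$ is small, then $\psi=\phi-\phi'$ satisfies, for $t\ge t_0$,
$$
\|\psi(t)-\E\psi(t)\|_2^2\le C\kappa^2\Big(\int_{t_0}^te^{-\mu(t-\tau)/2}|\E\psi(\tau)|^2d\tau+e^{-\mu(t-t_0)/2}\Big).
$$
\end{lemma}

\begin{proof}
For $s\ge t_0$, the field $\zeta=D_{s,w}\psi$ vanishes at time $s$ and solves
$$
\partial_t\zeta=\cL\zeta+(r-\cS)\zeta-(D_{s,w}\cS)\psi.
$$
By \eqref{secant}, Lemma \ref{absorb} applies with $p=2$, $f_2=0$ and $Y=e^{r_0(\tau-s)}|\psi|$. It gives
$$
\|D_{s,w}\psi(t,x)\|_2^2\le C\,\Gamma_{s,w}(t,x)^2e^{(2\lambda-\mu)(t-s)}\int_s^t\|\psi(\tau)\|_2^2\,d\tau.
$$
For $s<t_0$ we use \eqref{response} for each solution. We insert these bounds in \eqref{poincare} and note that
$$
2T\int_u^\infty e^{(2\lambda-\mu)u'}g(u')\,du'\le\kappa^2e^{-\mu u}.
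$$
With $v=\|\psi-\E\psi\|_2^2$, the result is
$$
v(t)\le C\kappa^2\int_{t_0}^te^{-\mu(t-\tau)}\big(v(\tau)+|\E\psi(\tau)|^2\big)d\tau+C\kappa^2e^{-\mu(t-t_0)}.
$$
If $C\kappa^2\le\mu/2$, Gronwall's inequality finishes the proof.
\end{proof}

\subsection{Stationary solutions and the equation of state}

Fix a unit vector $\be$, and let $\mathcal R=[-R,R]\times[-r_0,r_0]$.

\begin{pro}\label{stat}
Let $\kappa$ be small and $(m,r)\in\mathcal R$. There is a number $H(m,r)$, odd in $m$ and independent of $\be$, such that \eqref{model} with $\bh=H(m,r)\be$ has a stationary solution $\phi^m$ satisfying \eqref{order} with $m_*$ replaced by $m$.
\end{pro}

\begin{proof}
\emph{Step 1: prescribing the mean.} For $n\ge0$, let $\phi^{\bh}$ be the solution started from $m\be$ at time $-n$. We look for $\bh$ with
\begin{equation}\label{volterra}
\bh(t)=\E\cN(\phi^{\bh}(t))-rm\be.
\end{equation}
By \eqref{kato}, $|\phi^{\bh}-\phi^{\bh'}|(t)\le\int_{-n}^te^{r_0(t-s)}|\bh-\bh'|\,ds$. So \eqref{volterra} is a locally Lipschitz Volterra equation. It has a unique continuous solution, which continues as long as it stays bounded. By \eqref{mean}, $\frac d{dt}(\E\phi^{\bh}-m\be)=r(\E\phi^{\bh}-m\be)$, so $\E\phi^{\bh}\equiv m\be$. Then \eqref{response} bounds $\bh$, and the solution is global.

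We denote this solution by $(\phi_n,\bh_n)$. By uniqueness and $O(N)$ covariance, $\bh_n=h_n\be$, with $h_n$ odd in $m$ and independent of $\be$.

\emph{Step 2: the limit $n\to\infty$.} For $n'\ge n$ the difference $\phi_n-\phi_{n'}$ has mean zero. Lemma \ref{slave} gives
$$
\|\phi_n(t)-\phi_{n'}(t)\|_2^2\le Ce^{-\mu(t+n)/2}.
$$
All moments are bounded by \eqref{response}. Hence $\phi_n(t,x)$ converges in every $L^p(\Omega)$ to a limit $\phi^m(t,x)$, uniformly in $x$ and locally uniformly in $t$. A time shift only changes $n$, so $\phi^m$ is stationary and $h_n(t)$ tends to a constant $H(m,r)$, with
\begin{equation}\label{Hdef}
H(m,r)\be=\E\cN(\phi^m)-rm\be.
\end{equation}

To see that $\phi^m$ is a tempered solution, fix $p>d+1$. H\"older's inequality gives, for $0<\tau\le2$,
$$
|P_\tau f(x)|\le C_{M,p}\,\tau^{-d/2p}\langle x\rangle\,\|\langle\cdot\rangle^{-1}f\|_{L^p(\R^d)}.
$$
We use this in the Duhamel formula for $\phi_n-\phi_{n'}$ from any time $s$. It shows that the supremum of $\langle x\rangle^{-1}|\phi_n-\phi_{n'}|$ over $[s+1,s+2]\times\R^d$ tends to $0$ in $L^p(\Omega)$. So we may pass to the limit in the equation.

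\emph{Step 3: correlations.} By \eqref{poincare} and \eqref{response} for $\phi_n$, and then in the limit,
$$
|\mathrm{Cov}(\phi^m(t,x),\phi^m(t,x'))|\le CT\int_0^\infty e^{2r_0u}\int(\mathbb H_u*\rho)(z)\,(\mathbb H_u*\rho)\big(z+e^{-uM}(x-x')\big)\,dz\,du.
$$
The inner integral is at most $g(u)$ and tends to $0$ as $|x-x'|\to\infty$. Dominated convergence gives \eqref{order}.
\end{proof}

\begin{pro}\label{eos}
If $\kappa$ is small, then $H\in C^3(\mathcal R)$ and
$$
\|H-(m^3-rm)\|_{C^3(\mathcal R)}\le C\kappa^2,\qquad\|\phi^m(t)-\phi^{m'}(t)\|_2\le C|m-m'|.
$$
\end{pro}

\begin{proof}
We fix $n$ and regard $\phi=\phi_n$ as a function of $(m,r)$. Let $\delta_1,\dots,\delta_4$ be difference quotients, each in $m$ or in $r$, with arbitrary nonzero steps, and with all evaluation points in $\mathcal R$. Let $p_k=3^{5-k}$. We claim that for $0\le k\le4$ the field $\psi=\delta_k\cdots\delta_1\phi$ satisfies
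\begin{equation}\label{claim}
\sup_t\|\psi(t)\|_{p_k}+[\psi]_{p_k}\le C,
\end{equation}
uniformly in $n$, in the base point and in the steps. For $k=0$ this is \eqref{response}.

Let $k\ge1$ and assume \eqref{claim} for lower orders. Denote by $\phi^+$ the solution at the point shifted by the step of $\delta_1$, and let $\cS=\cS(\phi,\phi^+)$. The noise cancels in a difference, and
$$
\partial_t\delta_1\phi=\cL\delta_1\phi+(r-\cS)\delta_1\phi+(\delta_1r)\phi^++\delta_1\bh_n.
$$
We apply $\delta_2,\dots,\delta_k$, using the rule $\delta(XY)=X\,\delta Y+(\delta X)\,Y^{\rm shifted}$. This gives
$$
\partial_t\psi=\cL\psi+(r-\cS)\psi+f.
$$
Here $f$ is a deterministic function of time plus a bounded number of linear and trilinear expressions, with bounded coefficients, in difference quotients of $\phi$ of order at most $k-1$. Since $p_{k-1}=3p_k$, the product rule and H\"older's inequality give $[f]_{p_k}\le C$.

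For $s\ge-n$, the field $\zeta=D_{s,w}\psi$ vanishes at time $s$ and solves
$$
\partial_t\zeta=\cL\zeta+(r-\cS)\zeta-(D_{s,w}\cS)\psi+D_{s,w}f.
$$
Let $L=\sup_t\|\psi(t)\|_{p_k}$, which is finite for fixed steps. By \eqref{secant}, Lemma \ref{absorb} applies with $K(\tau)=e^{\lambda(\tau-s)}(L+[f]_{p_k})$, and it yields $[\psi]_{p_k}\le C(L+1)$. On the other hand, $|\E\psi|=|\delta_k\cdots\delta_1m|\le1$. So \eqref{fluct} gives $L\le1+C\kappa(L+1)$. For small $\kappa$ this proves \eqref{claim}. The case $k=1$ gives the second assertion of the proposition.

Put $\eta=\phi-m\be$. By \eqref{claim} and \eqref{fluct}, all difference quotients of $\eta$ of order $0$ to $4$ are bounded by $C\kappa$ in $L^3(\Omega)$. Since $\E\eta=0$, equation \eqref{volterra} becomes
$$
h_n-(m^3-rm)=\E\big[m|\eta|^2+2m(\be\cdot\eta)^2+|\eta|^2\,\be\cdot\eta\big].
$$
All difference quotients of the right side, up to order $4$, are therefore bounded by $C\kappa^2$. These bounds pass to the limit $n\to\infty$. Letting the steps tend to zero, we see that $H-(m^3-rm)$ has norm at most $C\kappa^2$ in $W^{4,\infty}(\mathcal R)\subset C^3(\mathcal R)$.
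\end{proof}

\subsection{Proof of Theorems \ref{lro} and \ref{crit}: elongational case}

\emph{Step 1: roots of the equation of state.} Since $H$ is odd in $m$, we have $H(m,r)=m\Psi(m^2,r)$, where
$$
\Psi(s,r)=\int_0^1\partial_mH(\vartheta\sqrt s,r)\,d\vartheta,\qquad\partial_s\Psi(s,r)=\frac12\int_0^1\!\!\int_0^1\vartheta^2\,\partial_m^3H(\vartheta\vartheta'\sqrt s,r)\,d\vartheta'd\vartheta.
$$
By Proposition \ref{eos}, $\Psi$ is $C^1$ on $[0,R^2]\times[-r_0,r_0]$ and
\begin{equation}\label{Psi}
\|\Psi-(s-r)\|_{C^1}\le C\kappa^2.
\end{equation}
So $\Psi(0,\cdot)$ is strictly decreasing and has a unique zero $r_c$, with $|r_c|\le C\kappa^2$.

Let $0\le h\le r_0^{3/2}$. Then $H(0,r)\le h<H(R,r)$, and we define $m_*=m(r,h)$ as the largest root of $H(m,r)=h$ in $[0,R]$. The following facts are immediate.
\begin{itemize}
\item There are at most three roots in $[-R,R]$, because $\partial_m^3H>0$.
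\item There is at most one positive root, because $\Psi(m^2,r)-h/m$ increases for $m>0$.
\item If $r\le r_c$, then $H$ is strictly increasing in $m$ and the root is unique.
\item $m(r,0)>0$ if and only if $r>r_c$.
\end{itemize}
Set $b_1=-\partial_r\Psi(0,r_c)$ and $b_2=\partial_s\Psi(0,r_c)$. Both equal $1+O(\kappa^2)$, and
$$
\Psi(s,r)=b_2s-b_1(r-r_c)+o(s+|r-r_c|).
$$
This gives \eqref{exp1}. For $r\ne r_c$, the inverse function theorem gives $\partial_hm(r,0+)=1/\partial_mH(m(r,0),r)$. The denominator is $\Psi(0,r)$ if $r<r_c$, and $2m^2\partial_s\Psi(m^2,r)$ with $m=m(r,0)$ if $r>r_c$. This gives \eqref{exp2}.

It remains to show that the solution started from $a\be$ converges to $\phi^{m_*}$.

\emph{Step 2: an equation for the mean.} Let $\phi$ be this solution, started at time $0$. By symmetry, $\E\phi(t)=m(t)\be$ for a scalar function $m(t)$. From \eqref{mean} and \eqref{response}, as long as $|m|\le R$,
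\begin{equation}\label{rough}
\dot m=h+rm-m^3+O(\kappa^2).
\end{equation}
The right side is negative at $m=R$ and positive at $m=-R$. So $|m|\le R$ and $|\dot m|\le C$ for all time.

Fix $t$ and apply Lemma \ref{slave}, with $t_0=0$, to $\phi$ and the solution $\phi_n$ with prescribed mean $m(t)$. Their difference has mean $(m(\tau)-m(t))\be$ at time $\tau$, and $|m(\tau)-m(t)|^2\le(t-\tau)\int_\tau^t\dot m^2$. Letting $n\to\infty$, we obtain, with $\nu=\mu/4$,
\begin{equation}\label{memory}
\|\phi(t)-\phi^{m(t)}(t)\|_2^2\le C\kappa^2I(t),\qquad I(t)\equiv\int_0^te^{-\nu(t-u)}\dot m(u)^2du+e^{-\nu t}.
\end{equation}
Next, $|\E\cN(\phi)-\E\cN(\phi^{m(t)})|\le\|\cS\|_2\|\phi-\phi^{m(t)}\|_2$ and $\|\cS\|_2\le C$. Thus \eqref{mean} and \eqref{Hdef} give
\begin{equation}\label{ode}
\dot m=h-H(m,r)+\mathcal E(t),\qquad\mathcal E(t)^2\le C\kappa^2I(t).
\end{equation}

\emph{Step 3: convergence to a root.} Let $G$ be a primitive of $H(\cdot,r)-h$. By \eqref{ode},
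$$
\frac d{dt}G(m)=(\mathcal E-\dot m)\dot m\le-\tfrac12\dot m^2+\tfrac12\mathcal E^2,\qquad\int_0^t\mathcal E^2\le C\kappa^2\Big(1+\int_0^t\dot m^2\Big).
$$
Since $G$ is bounded and $\kappa$ is small, $\dot m$ and $\mathcal E$ belong to $L^2(0,\infty)$. It follows that $I(t)\to0$. It also follows that the Lipschitz function $H(m(t),r)-h$ is square integrable, so it tends to $0$. The set of roots is finite, and hence $m(t)$ converges to a root $m_\infty$. By \eqref{memory} and Proposition \ref{eos}, $\|\phi(t)-\phi^{m_\infty}(t)\|_2\to0$.

\emph{Step 4: the root is $m_*$.} If $r\le r_c$ there is nothing to prove, so let $r>r_c$. Fix $\epsilon\in(0,a)$ with $4\epsilon^2\le\nu/8$, and take $\kappa$ small in terms of $\epsilon$. If $m(t)>\epsilon/4$ for all $t$, then $m_\infty$ is a positive root, so $m_\infty=m_*$.

Otherwise $m$ reaches $\epsilon/4$ for a first time, and $\dot m\le0$ at that time. Then \eqref{rough} gives $r+4h/\epsilon\le\epsilon^2/8$. Since $r>r_c\ge-C\kappa^2$, we deduce that
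$$
|r|\le\epsilon^2/8,\qquad m^3-rm-h\ge\epsilon^3/16\quad\text{for }m\in[\epsilon/2,R].
$$
Thus $m_*<\epsilon/2$, and $\dot m<0$ whenever $m\ge\epsilon/2$. Let $t_1$ be the time at which $m(t_1)=\epsilon$. Then $m\le\epsilon$ afterwards. Put $\ell=m-m_*$, so that $\ell(t_1)\ge\epsilon/2$. We claim that
\begin{equation}\label{cone}
|\dot\ell(t)|<\tfrac\nu4\,\ell(t)\qquad\text{for all }t\ge t_1.
\end{equation}
Suppose that \eqref{cone} holds on $[t_1,t)$, which is an empty assumption if $t=t_1$. Then
$$
0<\ell(u)\le e^{\nu(t-u)/4}\ell(t)\quad\text{for }t_1\le u\le t,\qquad\text{and so}\qquad e^{-\nu(t-t_1)/4}\le2\ell(t)/\epsilon.
$$
Using $|\dot m|\le C$ on $[0,t_1]$, we get $I(t)\le C\ell(t)^2+Ce^{-\nu(t-t_1)}\le C\epsilon^{-2}\ell(t)^2$. On $[0,\epsilon]$ we have $|\partial_mH|\le4\epsilon^2$. Hence \eqref{ode} gives
$$
|\dot\ell(t)|\le(4\epsilon^2+C\kappa/\epsilon)\,\ell(t)<\tfrac\nu4\,\ell(t).
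$$
By continuity, \eqref{cone} holds for all $t\ge t_1$. So $m(t)>m_*$ for these times, and $m_\infty\ge m_*$. As $m_*$ is the largest root, $m_\infty=m_*$. This proves Theorem \ref{crit}, with $\phi^*=\phi^{m_*}$.

For Theorem \ref{lro} we take $r_0=r$, $a=\sqrt r$ and $h=0$. Then $r>r_c$ for small $\kappa$, and \eqref{Psi} gives $m_*^2=r+O(\kappa^2)$. \qed

\subsection{Proof of Theorem \ref{couette}: Couette case}

In the coordinates $y=e^{-tM}x$ the transport term disappears. On each bounded time interval, \eqref{spin} becomes an equation with a monotone, coercive and Lipschitz operator and Hilbert-Schmidt additive noise in $L^2(\R^2,\langle y\rangle^{-4}dy)$. By \cite{kr} it has a unique variational solution, with $\theta(t)\in L^2(\Omega;L^2_{\rm loc})$. Since $V$ is even, $\theta$ and $-\theta$ have the same law.

Let $k\in L^2(\R_+\times\R^2)$, and let $\theta^k$ be the solution with $\dot W$ replaced by $\dot W+k$. As is usual for gradient models \cite{fs}, the difference $\psi=\theta^k-\theta$ solves a linear equation:
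$$
\partial_t\psi+Ax_2\partial_1\psi=\nabla\cdot(\mathsf a\nabla\psi)+\sqrt{2T}\,\rho*k,\qquad\psi(0)=0,\qquad\mathsf a=\int_0^1\nabla^2V(\nabla\theta+\vartheta\nabla\psi)\,d\vartheta.
$$
By uniqueness in the weighted space, $\psi$ is the $L^2$ energy solution.

Fix $t$ and $\varphi\in C_c^\infty$ with $\|\varphi\|_{L^1}=1$. Let $u$ solve
$$
\partial_\tau u-Ax_2\partial_1u=\nabla\cdot(\mathsf a(t-\tau)\nabla u),\qquad u(0)=\varphi.
$$
By duality, $\langle\psi(t),\varphi\rangle=\sqrt{2T}\int_0^t\langle\rho*k(t-\tau),u(\tau)\rangle\,d\tau$. Young's inequality and Lemma \ref{nash} give
$$
|\langle\psi(t),\varphi\rangle|^2\le CT\|k\|_{L^2}^2\int_0^\infty\min\Big\{1,\frac1{\tau(1+A\tau)}\Big\}d\tau\le CT\log(1+A^{-1/2})\,\|k\|_{L^2}^2=K\|k\|_{L^2}^2.
$$
So the centered variable $\langle\theta(t),\varphi\rangle$ is $\sqrt K$-Lipschitz along Cameron-Martin directions. By \cite{es}, such a variable has a Malliavin derivative of norm at most $\sqrt K$. The Gaussian Poincar\'e inequality then gives $\E\langle\theta(t),\varphi\rangle^2\le K$.

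Letting $\varphi$ run through an approximate identity, we get $\E\theta(t,x)^2\le K$ for almost every $x$. The second estimate follows from $\cos z\ge1-z^2/2$. \qed

\section{Appendix}

\noindent\emph{Proof of \eqref{det}.} Let $c=\cosh\sigma u$ and $s=\sigma^{-1}\sinh\sigma u$. The planar block of $e^{-uM}$ has rows $(c,-As)$ and $(-Bs,c)$. Let $I_1,I_2,I_3$ be the integrals of $c^2,s^2,cs$ over $u\in[0,t]$. Then
$$
\mathscr D=(I_1+A^2I_2)(I_1+B^2I_2)-(A+B)^2I_3^2=(I_1-\sigma^2I_2)^2+(A+B)^2(I_1I_2-I_3^2).
$$
Here
$$
I_1=\frac{\sinh2\sigma t}{4\sigma}+\frac t2,\qquad\sigma^2I_2=\frac{\sinh2\sigma t}{4\sigma}-\frac t2,\qquad I_3=\frac{\sinh^2\sigma t}{2\sigma^2}.
$$
Thus $I_1-\sigma^2I_2=t$ and $4\sigma^2(I_1I_2-I_3^2)=\sigma^{-2}\sinh^2\sigma t-t^2$. If $B=0$, then $c=1$ and $s=u$, so $I_1I_2-I_3^2=t^4/12$. \qed

\vskip .1in

\noindent\emph{Proof of Proposition \ref{wp}.} We work on a bounded time interval, and constants may depend on all the data. Since $\rho$ is smooth, the Gaussian field $Z=Z_{t_0}$ has bounded variance and satisfies
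$$
\E|Z(t,x)-Z(t',x')|^2\le C\langle x\rangle^2(|t-t'|+|x-x'|^2)\qquad\text{for }|x-x'|\le1.
$$
We apply Kolmogorov's criterion on unit cubes and sum over the cubes. This shows that $Z$ is continuous and that $\sup\langle x\rangle^{-2}|Z|$ has all moments.

Let $F(\phi)=r\phi-\cN(\phi)+\bh$. The field $u=\phi-Z$ must solve
$$
\partial_tu=\cL u+F(u+Z)=\cL u+\big(r-\cS(u+Z,Z)\big)u+F(Z).
$$
By \eqref{kato},
\begin{equation}\label{apriori}
|u(t)|\le C|\phi_0|+C\int_{t_0}^tP_{t-s}|F(Z(s))|\,ds.
\end{equation}
Replace $Z$ by $Z^j=\chi(x/j)Z$, where $\chi$ is a cutoff equal to $1$ on the unit ball. Picard iteration in bounded continuous functions, together with \eqref{apriori}, gives a solution $u^j$ on the whole interval. It satisfies a polynomial bound which is uniform in $j$.

The difference $u^j-u^l$ satisfies \eqref{kato} with zero initial value and $f_0=F(u^l+Z^j)-F(u^l+Z^l)$. This source is polynomially bounded, uniformly in $j$ and $l$, and vanishes for $|x|\le\min\{j,l\}$. So $u^j$ converges locally uniformly to an adapted tempered solution. Uniqueness follows from \eqref{kato}, and the moment bound follows from \eqref{apriori}. The same construction, with the matrix $\cN'(\phi)$ truncated, solves the linear equation \eqref{lin}. Its solution obeys the first bound in \eqref{response}.

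Finally, let $k$ be continuous and compactly supported, and let $\phi^\epsilon$ be the solution with $\dot W$ replaced by $\dot W+\epsilon k$. By \eqref{kato}, $|\phi^\epsilon-\phi|\le C\epsilon$ with a deterministic constant. Let $\zeta^k$ be the integral against $k$ of the solutions of \eqref{lin}. It solves the linearized equation with source $\sqrt{2T}\rho*k$. Hence $\phi^\epsilon-\phi-\epsilon\zeta^k$ solves the linearized equation with a source bounded by $C\epsilon^2(1+|\phi|)$. By \eqref{kato}, it is $O(\epsilon^2)$ in every $L^p(\Omega)$.

Thus $\phi(t,x)$ is differentiable in $L^p(\Omega)$ along a dense subspace of Cameron-Martin directions. The derivative is represented by the kernel \eqref{lin}, whose norm in $L^2(ds\,dw)$ is bounded by a deterministic constant. Weak and strong Sobolev spaces on Wiener space coincide \cite{su}, so this kernel is the Malliavin derivative. \qed

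\end{document}
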